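# A polynomial-time approximation scheme for agnostic learning of multi-index models under log-concave distributions

Claude

*Autonomous unpublished manuscript*

## Abstract

We show that multi-index models can be learned from arbitrary labels, under any unknown log-concave input distribution, to error $(1+\gamma)\mathrm{OPT}+\varepsilon$. For every fixed $\gamma>0$, the time is polynomial in the dimension and in $1/\varepsilon$. The result holds for squared loss and for classification, and needs only a fixed number of indices and a bound on how much the link oscillates. It covers all monotone single-index models, all functions of a fixed number of halfspaces, and neural networks of any fixed architecture with standard activations and arbitrary weights. For classification, the best previous scheme was quasi-polynomial. For regression, no constant-factor approximation was known under log-concave inputs, even for monotone single-index models.

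## 1. Introduction

A $K$-index model is a function $f(x)=g(Ax)$ with $A\in\mathbb R^{K\times d}$. Wang, Zarifis and Diakonikolas [WZD26] explain the tractability of several noiseless index problems by exhibiting vector fields aligned with the target direction. Their single-index results need Gaussian inputs, or links whose slope is bounded below on a half-line.

We address the learning question behind that work. If the labels are arbitrary, and neither the link nor the input distribution is known, how close can a polynomial-time algorithm come to the best error $\mathrm{OPT}$ in the class?

### 1.1 Previous results

**Regression.**

- Error $O(\mathrm{OPT})+\varepsilon$ is known for monotone single-index models under Gaussian inputs [WZDD25]. That paper notes that going beyond Gaussians is open even for a known link, such as a biased ReLU.
- Under isotropic log-concave inputs, [ZWDD24] treat monotone $b$-Lipschitz links with slope at least $a$ on the positive half-line. Their ratio is $\mathrm{poly}(b/a)$.
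- An approximation scheme is known for one unbiased ReLU, under a further sub-Gaussian assumption [DGKKS20].
- For deep ReLU networks, the algorithm of [CKM21] needs Gaussian inputs and clean labels, and its time is exponential in $1/\varepsilon$.

**Classification.**

- Under log-concave inputs, constant factors are known for homogeneous halfspaces [ABL17] and affine halfspaces [Zhe26].
- Approximation schemes are known for one halfspace under spherical or Gaussian inputs [Dan15, DKKTZ21].
- The strongest general result is due to Diakonikolas, Kane and Ma [DKM26]. For broad classes of Boolean multi-index models under log-concave inputs, they obtain error $(1+\gamma)\mathrm{OPT}+\varepsilon$ in time $\mathrm{poly}(d)\,2^{\mathrm{polylog}(1/\varepsilon)}$. The Gaussian refinement [DIKM26] is also quasi-polynomial in $1/\varepsilon$.

### 1.2 The result

Call a Borel set $A\subseteq\mathbb R^k$ **$m$-tame** if, for every affine subspace $E\subseteq\mathbb R^k$, both $E\cap A$ and $E\setminus A$ have at most $m$ connected components. Call $g:\mathbb R^k\to\mathbb R$ $m$-tame if every set $\{g>s\}$ is $m$-tame. Define
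$$\mathcal F=\mathcal F_{K,m}=\{x\mapsto g(Ax):\ A\in\mathbb R^{K\times d},\ g\text{ is }m\text{-tame}\}.$$

This class is closed under invertible affine changes of $x$, increasing affine changes of the output, and clipping of the output. Each nonconstant member equals $g(W^\top x)$, where $W$ has $k\le K$ orthonormal columns and $g$ is $m$-tame on $\mathbb R^k$.

**Theorem 1.** Fix integers $K,m,L\ge1$ and $\gamma>0$. For each task below there is a randomized algorithm with the following guarantee. It receives i.i.d. samples of any pair $(x,y)$ in which $x\in\mathbb R^d$ has a log-concave density. It runs in time polynomial in $d$, $1/\varepsilon$ and $\log(1/\delta)$. It outputs a decision tree $h$ of depth $O(\log(1/\varepsilon))$, with halfspace tests and constant leaves. With probability at least $1-\delta$:

**(a) Regression.** If $\mathbb Ey^2<\infty$, then
$$\mathbb E(y-h(x))^2\le(1+\gamma)\inf_{f\in\mathcal F,\ |f|\le1}\mathbb E(y-f(x))^2+\varepsilon .$$

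**(b) Classification.** If $y\in\{1,\dots,L\}$, then
$$\Pr[h(x)\ne y]\le(1+\gamma)\inf_f\Pr[f(x)\ne y]+\varepsilon .$$
Here the infimum is over all $f:\mathbb R^d\to\{1,\dots,L\}$ with $1\{f=c\}\in\mathcal F$ for every $c$.

If $|y|\le1$, the restriction $|f|\le1$ in (a) can be dropped, by clipping. A bound $|f|\le B$ costs a factor $\mathrm{poly}(B)$, by scaling. For isotropic $x$, this also handles unbounded $b$-Lipschitz models with $f(0)=0$ in time polynomial in $b$, since they have exponential tails.

The following consequences are new, to our knowledge.

1. **Monotone single-index models.** These are $1$-tame. Theorem 1 settles the constant-factor question for all log-concave inputs, for improper learning. The ratio $1+\gamma$ is new even for Gaussian inputs. Links with boundedly many monotone pieces, such as phase retrieval, are also covered.
2. **Neural networks.** Fix an architecture with ReLU, threshold, sigmoid, tanh or softplus units. As the weights vary, its links form a family definable in the o-minimal structure $\mathbb R_{\exp}$ [Wil96]. They are therefore $m$-tame for a single $m$ [vdD98, Ch. 3]. No bound on weights or condition numbers is needed.
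3. **Functions of $K$ halfspaces**, and convex sets or fixed-degree polynomial thresholds in $K$ linear forms. Here the quasi-polynomial time of [DKM26] becomes polynomial. This is new even for noiseless intersections of two affine halfspaces under log-concave inputs.
4. **Multiclass linear classifiers** with a fixed number $L$ of classes. Here [DKM26] obtained ratio $O(L)$ in quasi-polynomial time.

Under lattice assumptions, one cannot take $\gamma=0$, even for a Gaussian halfspace or ReLU [DKR23]. Nor can one allow unbounded oscillation [SZB21].

**Scope.** The learner is improper. The degree of the polynomial depends on $K,m,L,\gamma$; it comes from a compactness argument, and we do not estimate it. We count arithmetic operations on reals. We use the recently proved Kannan–Lovász–Simonovits (KLS) theorem [BKL26, BK26]. With only Klartag's earlier bound $O(\log d)$ on the Poincaré constant [Kla23], the same proof gives time $2^{\mathrm{polylog}\,d}\,\mathrm{poly}(1/\varepsilon)$.

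### 1.3 Method

As in [DKM26], we cut space recursively by halfspaces, which preserves log-concavity, and we use the Poincaré inequality to bound moment tensors. Our main step is a *scale-free* weak learner. Whenever the label has a constant correlation coefficient with a tame model, it finds a cut that reduces the average standard deviation of the label by a constant factor.

The difficulty is that the correlation may be carried by an event of tiny probability $p$. Moment methods then give a search space of dimension $\mathrm{polylog}(1/p)$, which is the source of the quasi-polynomial time in [DKM26].

We instead produce polynomially many subspaces of *constant* dimension. For one of them, the relevant measures approximately satisfy Gaussian integration by parts in the orthogonal directions. If no cut within that subspace helps, this identity forces the correlation to be spread out, so it cannot sit on a small tame set.

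## 2. Reduction to a weak learner

For a label $Y$ with $\mathbb EY=0$ and $\mathbb EY^2=1$, define the **advantage** of a halfspace $H$ by
$$\operatorname{adv}(H)=\max\big\{|\mathbb E[Y1_H(x)]|,\ |\mathbb E[(Y^2-1)1_H(x)]|\big\}.$$
Say that $y$ is **$\gamma$-uncorrelated** if $\operatorname{Cov}(y,f)\le\gamma\operatorname{sd}(y)\operatorname{sd}(f)$ for all square-integrable $f\in\mathcal F$.

**Theorem 2 (weak learner).** For all $K,m,\gamma$ there are $\alpha>0$ and an algorithm with the following property. Suppose $x$ is log-concave, $|y|\le1$ and $\operatorname{sd}(y)\ge\eta$. In time $\mathrm{poly}(d,1/\eta,\log(1/\delta))$, with probability at least $1-\delta$, the algorithm does one of two things:

- it returns a halfspace of advantage at least $\alpha$ for $Y=(y-\mathbb Ey)/\operatorname{sd}(y)$; or
- it correctly declares that $y$ is $\gamma$-uncorrelated.

Sections 3–5 prove Theorem 2. We first deduce Theorem 1. The potential below is a real-valued version of the splitting criterion of Kearns and Mansour [KM99]. The resulting partition is a scale-free analogue of those in [GKRSW22]. A subscript $Q$ denotes conditioning on $x\in Q$.

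**Proposition 3.** Let $x$ be log-concave, let $y_1,\dots,y_L\in[-1,1]$ be labels, and let $\eta\in(0,1/2)$. In time $\mathrm{poly}(d,1/\eta,\log(1/\delta))$ one can build a halfspace tree of depth $O(\log(1/\eta))$ such that the following holds with probability at least $1-\delta$. Apart from leaves of total mass at most $\eta$, for every leaf $Q$ and every $c$, either $\operatorname{sd}_Q(y_c)\le2\eta$ or $y_c$ is $\gamma$-uncorrelated on $Q$.

*Proof.* Consider a split with $p=\Pr[H]$ and $q=\mathbb E[Y^21_H]$. Put $S=p\operatorname{sd}(Y\mid H)+(1-p)\operatorname{sd}(Y\mid H^c)$. Bounding variances by second moments gives
$$S\le\sqrt{pq}+\sqrt{(1-p)(1-q)}\le\sqrt{1-(p-q)^2}.$$
Jensen's inequality and the law of total variance give $S^2\le1-(\mathbb E[Y1_H])^2$. Hence
$$S\le1-\operatorname{adv}(H)^2/2.\tag{1}$$

Set $D=\lceil4L\alpha^{-2}\log(4/\eta^2)\rceil$. Process each node $Q$ of depth less than $D$ as follows, using fresh samples.

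1. Estimate its mass. Stop if it is small, in such a way that we stop only below $\eta2^{-D-1}$ and continue only above $\eta2^{-D-2}$.
2. Sample from $Q$ by rejection. The conditional law of $x$ is log-concave because $Q$ is convex.
3. Estimate each $\operatorname{sd}_Q(y_c)$ to within $\eta/2$. Run the weak learner for each estimate that exceeds $3\eta/2$.
4. If some run returns a halfspace, split $Q$ by it.

There are at most $2^{D+1}=\mathrm{poly}(1/\eta)$ nodes, so all steps can be made to succeed simultaneously.

Let $\varphi(Q)=\prod_c(\operatorname{sd}_Q(y_c)+\eta)^{1/L}$, which lies in $[\eta,2]$. A split does not increase the average of any $\operatorname{sd}(y_c)+\eta$. By (1), for the label that caused the split, it multiplies that average by at most $1-\alpha^2/4$. By Hölder's inequality, it multiplies the average of $\varphi$ by at most $(1-\alpha^2/4)^{1/L}$.

Thus the nodes at depth $D$ have total mass at most $(2/\eta)e^{-\alpha^2D/(4L)}\le\eta/2$. The leaves stopped in step 1 also have total mass at most $\eta/2$. All other leaves have the stated property. ∎

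*Proof of Theorem 1.* It suffices to obtain error $(1+O(\gamma))\mathrm{OPT}+O(\varepsilon)$ when $\varepsilon\le\gamma\le1/2$. We analyze ideal leaf values. The tree has polynomially many leaves, so estimating these values from a fresh polynomial sample costs only $O(\varepsilon)$.

(a) Let $B=8/\varepsilon$, and let $y'$ be $y$ clipped to $[-B,B]$. Apply Proposition 3 to $y'/B$ with $\eta=\varepsilon/B^2$. On a leaf $Q$, let $h$ equal $\mathbb E_Qy'$ clipped to $[-1,1]$.

Fix $f\in\mathcal F$ with $|f|\le1$. On a nonexceptional leaf,
$$\operatorname{Var}_Q(y'-f)\ge(1-\gamma^2)\operatorname{Var}_Q(y')-4\eta^2B^2,\qquad|\mathbb E_Q(y'-f)|\ge|\mathbb E_Q(y'-h)|.$$
Write $\mathrm{err}$ and $\mathrm{err}'$ for squared loss against $y$ and $y'$. The exceptional leaves contribute at most $\eta(B+1)^2$ to $\mathrm{err}'(h)$. Summing over leaves gives
$$\mathrm{err}'(h)\le(1+\gamma)\,\mathrm{err}'(f)+O(\varepsilon).$$

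Clipping gives $\mathrm{err}'(f)\le\mathrm{err}(f)$. Moreover,
$$[\mathrm{err}(h)-\mathrm{err}(f)]-[\mathrm{err}'(h)-\mathrm{err}'(f)]=2\,\mathbb E[(y-y')(f-h)]\le\frac{4\,\mathbb Ey^2}{B}\le\varepsilon(\mathrm{err}(f)+1).$$
These three bounds prove (a).

(b) Apply Proposition 3 to $y_c=1\{y=c\}$ with $\eta=\varepsilon/(2L)$. Label each leaf by its most likely class. On a nonexceptional leaf, let $q,r\in\mathbb R^L$ be the laws of $y$ and $f(x)$. Then
$$\begin{aligned}\Pr\nolimits_Q[y=f]&=q\cdot r+\sum_c\operatorname{Cov}_Q(y_c,1\{f=c\})\\&\le q\cdot r+\tfrac\gamma2(2-|q|^2-|r|^2)+\varepsilon\\&\le q\cdot r+\gamma(1-q\cdot r)+\varepsilon.\end{aligned}$$
Hence $\Pr_Q[y\ne f]\ge(1-\gamma)(1-\max_cq_c)-\varepsilon$. Summing over leaves proves (b). ∎

## 3. Tools

For tensors, $\|\cdot\|$ is the Euclidean (Frobenius) norm. For $n\ge2$, call a log-concave law $\mu$ **$n$-isotropic** if $|\mathbb Ex|\le1/n$ and $\|\operatorname{Cov}(x)-I\|_{\rm op}\le1/n$. We use three known facts.

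- **(F1)** [LV07, §5] If $\mu$ is $n$-isotropic and $|u|=1$, then $\Pr[|u\cdot x|>t]\le Ce^{-ct}$. Hence $\mathbb E|u\cdot x|^j\le(Cj)^j$. Every $k$-dimensional orthogonal projection of $\mu$ has a log-concave density bounded by a constant $C_k$. Directly from the definition, $\mathbb E(u\cdot x)^2\le2$.
- **(F2)** [CS10, Prop. 2] If log-concave densities on $\mathbb R^k$ converge weakly to a density, then the limit is log-concave and the densities converge almost everywhere.
- **(F3)** (KLS; [BKL26, Thm. 1.1]) There is a universal $C_0$ such that $\operatorname{Var}_\mu q\le C_0\,\mathbb E_\mu|\nabla q|^2$ for all $n$-isotropic $\mu$ and all polynomials $q$.

### 3.1 Moment tensors

For a finite signed measure $\lambda$ with an exponential moment, let $M_\lambda(\theta)=\int e^{\theta\cdot x}d\lambda$. Given $\mu$, define
$$\Lambda=\log M_\mu,\qquad\kappa_j=\nabla^j\Lambda(0),\qquad P_j(x)=\nabla_\theta^j\frac{e^{\theta\cdot x}}{M_\mu(\theta)}\Big|_{\theta=0}.$$
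These are the cumulant tensors and the Appell polynomials of $\mu$. Also put
$$J_\lambda=M_\lambda/M_\mu,\qquad T_j(\lambda)=\nabla^jJ_\lambda(0)=\int P_j\,d\lambda.$$
The next bounds appear in [BKL26]. We derive them from (F3).

**Lemma 4.** Let $\mu$ be $n$-isotropic, and put $b_j=C_0^{j/2}j!$. For $j\ge1$, every tensor $S$ and every unit vector $v$,
$$\mathbb E\langle P_j,S\rangle^2\le b_j^2\|S\|^2,\qquad\|\kappa_{j+1}(v,\cdot)\|\le\sqrt2\,b_j .$$

*Proof.* We may assume that $S$ is symmetric. The definition gives $P_0=1$, $\mathbb EP_j=0$ for $j\ge1$, and $\partial_i\langle P_j,S\rangle=j\langle P_{j-1},S(e_i,\cdot)\rangle$. The first bound follows from (F3) by induction.

Differentiating $\partial_v\Lambda(\theta)=\mathbb E[(v\cdot x)e^{\theta\cdot x}]/M_\mu(\theta)$ gives $\kappa_{j+1}(v,\cdot)=\mathbb E[(v\cdot x)P_j]$. The second bound follows by Cauchy–Schwarz. ∎

### 3.2 Polynomials on slices

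Conditioning on a slice whose density is not small cannot greatly increase the norm of a low-degree polynomial.

**Lemma 5.** Let $x$ have a log-concave density $\rho(u,z)$ on $\mathbb R^k\times\mathbb R^{d-k}$. Let $U$ be its first component, with density $\pi(u)=\int\rho(u,z)\,dz$. If $\pi(u_0)>0$ and $q$ is a polynomial of degree at most $j$, then
$$\pi(u_0)\,\mathbb E[q^2\mid U=u_0]\le2^k144^j\,\|\pi\|_\infty\,\mathbb Eq^2 .$$

*Proof.* Take $u_1$ with $\pi(u_1)>0$, and let $\rho_i=\rho(u_i,\cdot)/\pi(u_i)$ for $i=0,1$. Let $z\mapsto z_1$ be the Brenier map from $\rho_0$ to $\rho_1$. Put
$$u_s=(1-s)u_0+su_1,\qquad z_s=(1-s)z+sz_1.$$

By [McC97], if $z\sim\rho_0$ then $z_s$ has a density $\rho_s$. Almost surely, $\rho_0(z)=\rho_s(z_s)\det((1-s)I+sDz_1)$ with $Dz_1\succeq0$. Concavity of $\log\det$ gives $\rho_s(z_s)\le\rho_0(z)^{1-s}\rho_1(z_1)^s$. Log-concavity of $\rho$ then gives
$$\rho(u_s,z_s)\ge\min\{\pi(u_0),\pi(u_1)\}\,\rho_s(z_s)\ge\frac{\pi(u_0)\pi(u_1)}{\|\pi\|_\infty}\,\rho_s(z_s).$$
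If $d=k$, the fibers are points and this inequality is immediate.

Write $\psi(u)=\int q(u,z)^2\rho(u,z)\,dz$. We obtain
$$\psi(u_s)\ge\frac{\pi(u_0)\pi(u_1)}{\|\pi\|_\infty}\int q(u_s,z_s)^2\rho_0(z)\,dz.$$

For fixed $z$, the function $p(s)=q(u_s,z_s)$ is a polynomial of degree at most $j$. Map $[1/2,1]$ affinely onto $[-1,1]$, so that $0$ goes to $-3$. The $i$th Legendre polynomial has absolute value at most $6^i$ at $-3$. Expanding $p$ in this basis and applying Cauchy–Schwarz gives
$$p(0)^2\le(j+1)^236^j\cdot2\int_{1/2}^1p(s)^2ds\le144^j\cdot2\int_{1/2}^1p(s)^2ds .$$
Therefore
$$\frac{\pi(u_0)\pi(u_1)}{\|\pi\|_\infty}\,\mathbb E[q^2\mid U=u_0]\le144^j\cdot2\int_{1/2}^1\psi(u_s)\,ds.$$
Now integrate over $u_1$, using $\int\psi(u_s)\,du_1=s^{-k}\mathbb Eq^2\le2^k\mathbb Eq^2$. ∎

### 3.3 Tame sets

Tame sets form a uniformity class in the sense of [BT67]. The counting argument is of Vitushkin's type; see [YC04].

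**Lemma 6.** Suppose finite measures $\lambda_n$ on $\mathbb R^k$ converge weakly to an absolutely continuous measure $\lambda$. Then $\sup_A|\lambda_n(A)-\lambda(A)|\to0$, where the supremum is over $m$-tame sets $A$.

*Proof.* Cut a large cube into $s^k$ congruent cells. Call a closed face of a cell, possibly the whole cell, *mixed* if it meets both $A$ and $A^c$. Call it *minimal* if it is mixed and none of its proper faces is mixed. Every mixed cell has a minimal face.

We claim that an $i$-dimensional grid subspace $E$ contains at most $4m$ minimal faces of dimension $i$.

If $i=1$, the set $A\cap E$ has fewer than $2m$ boundary points in $E$. Every mixed edge contains one, and each lies in at most two edges of $E$.

If $i\ge2$, adjacent facets of a minimal face intersect. So its whole relative boundary lies in $A$, or its whole relative boundary lies in $A^c$. Its relative interior therefore contains an entire component of $E\setminus A$ or of $E\cap A$. There are at most $2m$ such components. This proves the claim.

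There are at most $2^k(s+1)^{k-1}$ grid subspaces of positive dimension, and each face lies in at most $2^k$ cells. So mixed cells occupy a fraction $O_{k,m}(1/s)$ of the cube. Their $\lambda$-measure tends to zero as $s\to\infty$, uniformly in $A$.

Taking the cells half-open, we have
$$|\lambda_n(A)-\lambda(A)|\le\sum_{\text{cells }c}|\lambda_n(c)-\lambda(c)|+\lambda(\text{mixed cells})+(\lambda_n+\lambda)(\text{outside the cube}).$$
Let $n\to\infty$, then let $s\to\infty$, and then enlarge the cube. ∎

### 3.4 Consequences of a Stein identity

**Lemma 7.** Let $\lambda$ be a finite measure on pairs $(u,z)\in\mathbb R^k\times\mathbb R^k$, with $\int e^{c(|u|+|z|)}d\lambda<\infty$ for some $c>0$. Let $\lambda^U$ be its $u$-marginal, and let $\Gamma\succeq0$. Suppose that for all $a,\theta\in\mathbb R^k$ and $j\ge0$,
$$\int(a\cdot z)(\theta\cdot u)^j\,d\lambda=j\,(a^\top\Gamma\theta)\int(\theta\cdot u)^{j-1}d\lambda,\tag{2}$$
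where the right side is zero for $j=0$.

1. If the projection of $\lambda^U$ onto $\ker\Gamma$ is absolutely continuous, then so is $\lambda^U$. The hypothesis is vacuous when $\ker\Gamma=\{0\}$.
2. If $\lambda$ is a probability measure and $\theta\cdot u$ is bounded above almost surely, then $\theta\in\ker\Gamma$.

*Proof.* Consider the identity
$$\int(a\cdot z)e^{s\theta\cdot u}d\lambda=s\,(a^\top\Gamma\theta)\int e^{s\theta\cdot u}d\lambda.\tag{3}$$
Both sides are analytic in $s$ in a strip around the imaginary axis. By (2), they have the same Taylor series at zero. So (3) holds throughout the strip.

For part 1, take $s=i$. By uniqueness of Fourier transforms, the distributional derivative $-\partial_{\Gamma a}\lambda^U$ is the $u$-marginal of the finite signed measure $(a\cdot z)\lambda$. Hence translating $\lambda^U$ by $\Gamma a$ changes it by at most $|a|\int|z|\,d\lambda$ in total variation.

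It follows that $\lambda^U$ is a total-variation limit of its convolutions with Gaussians on $\operatorname{range}\Gamma=(\ker\Gamma)^\perp$. Each such convolution is absolutely continuous, by the hypothesis and Fubini's theorem. So the limit is absolutely continuous.

For part 2, let $b$ be the essential supremum of $\theta\cdot u$. Then (3) extends analytically to all $s>0$. Let $\mathbb E_s$ denote expectation under the probability measure proportional to $e^{s\theta\cdot u}\lambda$. Taking $a=\theta$ in (3) gives $\mathbb E_s[\theta\cdot z]=s\,\theta^\top\Gamma\theta$.

The relative entropy of this measure with respect to $\lambda$ is at most $sb-\log\int e^{s\theta\cdot u}d\lambda$. This is $o(s)$ as $s\to\infty$, by the definition of $b$. For small $c'>0$, the Gibbs variational inequality gives
$$c's\,\theta^\top\Gamma\theta\le\log\int e^{c'\theta\cdot z}d\lambda+o(s).$$
Hence $\theta^\top\Gamma\theta=0$. ∎

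## 4. When a list of directions contains a good cut

Fix $K,m$, and put $\beta_j=2^K144^j$. An **$n$-configuration** consists of the following objects, in any dimension $d$.

- A pair $(x,Y)$ with $\mathbb EY=0$, $\mathbb EY^2=1$ and $x\sim\mu$, where $\mu$ is $n$-isotropic. Define
$$\tau(S)=\mathbb E[Y1_S(x)],\qquad\nu(S)=\mathbb E[Y^21_S(x)].$$
- A matrix $W$ with $k\le K$ orthonormal columns, and a variable $F=g(U)$ with $\mathbb EF^2=1$. Here $U=W^\top x$ has density $\pi$, and $g$ is $m$-tame.
- A subspace $V$, and a finite nonempty list $\mathcal L$ of unit vectors that contains a $(1/n)$-net of the unit sphere of $V$.
- A finitely supported probability measure $\hat\nu$, and measures $0\le\lambda_\ell\le\hat\nu$ for $\ell=1,\dots,n$.

These objects must satisfy four conditions for all $j,\ell,R,B\in\{1,\dots,n\}$.

**(C1)** For every halfspace $H$, $|\hat\nu(H)-\nu(H)|\le1/n$.

**(C2)** With $h_R(u)=\int\min\{(u\cdot x)^2/R^2,1\}\,d\hat\nu$,
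$$\sup_{|u|=1}h_R(u)\le10\max_{v\in\mathcal L}h_R(v)+1/n.$$

**(C3)** For all unit vectors $u$,
$$\int(u\cdot x)^{2j}d\lambda_\ell\le2\ell^2\beta_j\big(\mathbb E(u\cdot x)^{2j}+1\big).$$
In addition,
$$\lambda_\ell(|F|>B)\ge\mathbb E\big[\min(Y^2,F^2);\ |F|>B,\ \pi(U)\ge\|\pi\|_\infty/\ell\big]-3/\ell .$$

**(C4)** For all unit vectors $r\perp V$ and all $\lambda\in\{\tau,\lambda_1,\dots,\lambda_n\}$,
$$\|T_j(\lambda)(r,\cdot)\|\le1/n.$$
If $j\ge3$, then also $|\kappa_j(r,w,\dots,w)|\le1/n$ for all unit $w\in\operatorname{range}W$.

In the algorithm, $\hat\nu$ is the empirical version of $\nu$, and $\lambda_\ell$ is obtained from it by removing outliers.

**Theorem 8.** For all $K,m$ and $\gamma>0$ there is an $n\ge2$ with the following property. In every $n$-configuration with $\mathbb E[YF]\ge\gamma$, some halfspace $\{v\cdot x>t\}$ with $v\in\mathcal L$ has advantage at least $1/n$.

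*Proof.* Suppose there is a counterexample for every $n$. We suppress the index $n$ and pass to subsequences freely. All limits are as $n\to\infty$. The dimension $d$ may vary, but all limit measures will live on $\mathbb R^k$ or $\mathbb R^{2k}$.

We may assume that $k$ is constant. Let $\Pi$ be the orthogonal projection onto $V^\perp$, and put $Z=W^\top\Pi x$. We may assume that $W^\top\Pi W\to\Gamma\succeq0$.

By (F1) and (F2), we may also assume that $\pi$ converges, weakly and almost everywhere, to a log-concave density $\pi_\infty$. Let $\Omega$ be the interior of its support.

**Step 1: the correlation comes from large values of $F$.**

For $v\in\mathcal L$, we have
$$|\mathbb E[Y1\{v\cdot x>t\}]|\le\min\{1/n,\ Ce^{-c|t|}\}.$$
The first bound is our assumption. The second follows from (F1), Cauchy–Schwarz and $\mathbb EY=0$. For fixed $j\ge1$, therefore,
$$\mathbb E[Y(v\cdot x)^j]=\int_{\mathbb R}jt^{j-1}\,\mathbb E[Y1\{v\cdot x>t\}]\,dt\to0$$
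uniformly over $\mathcal L$. By (F1), the left side is $O_j(1)$-Lipschitz in $v$ on the unit ball. So the convergence is uniform on the unit ball of $V$.

For $|w|\le1$, the $j$th Taylor coefficients in $s$ of $M_\mu(sw)$ and $1/M_\mu(sw)$ are $O_j(1)$. Since $J_\tau=M_\tau/M_\mu$, we get $T_j(\tau)(v,\dots,v)\to0$ uniformly on the unit ball of $V$.

By (C4), replacing a unit vector $w$ by its projection onto $V$ changes $T_j(\tau)(w,\dots,w)$ by at most $j/n$. So this quantity tends to zero uniformly over all unit $w$. Multiplying back by $M_\mu$ gives
$$\sup_{|w|=1}|\mathbb E[Y(w\cdot x)^j]|\to0.\tag{4}$$

Consider the two measures $A\mapsto\mathbb E[Y^\pm1\{U\in A\}]$ on $\mathbb R^k$, where $Y^\pm$ are the positive and negative parts of $Y$. Each gives $A$ mass at most $\Pr[U\in A]^{1/2}$. By (F1), they have absolutely continuous weak limits with exponential tails, and their moments converge.

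By (4) and $\mathbb EY=0$, the two limits have the same moments, so they coincide. Lemma 6 now shows that $\mathbb E[Y1\{F>s\}]\to0$ uniformly in $s$.

Fix $B$. The clipping of $F$ to $[-B,B]$ equals $-B+\int_{-B}^B1\{F>s\}\,ds$. Its inner product with $Y$ therefore tends to zero. Hence
$$\mathbb E[|YF|;\ |F|>B]\ge\gamma-o(1).$$
Now $Y^2F^2=\min(Y^2,F^2)\max(Y^2,F^2)$ and $\mathbb E\max(Y^2,F^2)\le2$. Cauchy–Schwarz gives
$$\liminf\ \mathbb E[\min(Y^2,F^2);\ |F|>B]\ge\gamma^2/2\qquad\text{for every fixed }B.\tag{5}$$

**Step 2: the limits of $\mu$, $\nu$ and $\hat\nu$ agree on $\ker\Gamma$.**

Let $v\in\mathcal L$. By our assumption and (C1), the distribution functions of $v\cdot x$ under $\mu$, $\nu$ and $\hat\nu$ differ by at most $2/n$. Hence $h_R(v)\le2/R^2+4/n$. By (C2), for each fixed integer $R$,
$$\sup_{|u|=1}\hat\nu(|u\cdot x|>R)\le20/R^2+O(1/n).\tag{6}$$
The same bound holds for $\nu$ by (C1), and for $\mu$ by Markov's inequality. We may therefore assume that the laws of $U$ under $\nu$ and $\hat\nu$ converge to probability measures $\nu_\infty$ and $\hat\nu_\infty$.

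Let $\theta\in\ker\Gamma$ be a unit vector. Then $|\Pi W\theta|\to0$, so there are $v\in\mathcal L$ with $|W\theta-v|\to0$. By (6), $(W\theta-v)\cdot x\to0$ in probability under all three measures. Thus $\theta\cdot U$ has the same limit law under all three. By the Cramér–Wold theorem,
$$\pi_\infty,\ \nu_\infty\text{ and }\hat\nu_\infty\text{ have the same projection onto }\ker\Gamma.\tag{7}$$

**Step 3: a Stein identity holds in the other directions.**

Let $\lambda$ be $\mu$, or $\lambda_\ell$ for a fixed $\ell$. By (F1) and (C3), each coordinate of $(U,Z)$ has $2j$th moment at most $(C'j)^{2j}$ under $\lambda$ for $j\le n$. Here $C'$ depends only on $\ell$ and $K$. Along a subsequence, the image of $\lambda$ under $(U,Z)$ therefore converges, weakly and in all moments, to a measure with an exponential moment.

Fix unit vectors $a,\theta\in\mathbb R^k$. Put $r=\Pi Wa$ and $w=W\theta$. Differentiating $M_\lambda=M_\mu J_\lambda$ gives
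$$\partial_rM_\lambda(sw)-s(r\cdot w)M_\lambda(sw)=M_\lambda(sw)\big[\partial_r\Lambda(sw)-s\,r\cdot w\big]+M_\mu(sw)\,\partial_rJ_\lambda(sw).$$

Every fixed Taylor coefficient of the bracket is $O(1/n)$. For orders zero and one, this follows from $n$-isotropy. For higher orders, it follows from (C4). The same bound holds for $\partial_rJ_\lambda(sw)$, by (C4) or because $J_\mu=1$. The coefficients of $M_\lambda(sw)$ and $M_\mu(sw)$ stay bounded. Comparing coefficients gives
$$\int(r\cdot x)(w\cdot x)^jd\lambda-j(r\cdot w)\int(w\cdot x)^{j-1}d\lambda\to0 .$$
Here $r\cdot x=a\cdot Z$, $w\cdot x=\theta\cdot U$ and $r\cdot w\to a^\top\Gamma\theta$. So the limit measure satisfies (2).

**Step 4: contradiction.**

Apply part 2 of Lemma 7 to the limit obtained from $\mu$. Every halfspace containing the convex set $\Omega$ has its normal in $\ker\Gamma$. Hence membership in $\Omega$ depends only on the projection onto $\ker\Gamma$. By (7),
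$$\nu_\infty(\Omega)=\hat\nu_\infty(\Omega)=1.$$

Choose a compact set $\Omega_0\subset\Omega$ whose interior has $\nu_\infty$-measure greater than $1-\gamma^2/8$. Then $\nu(U\notin\Omega_0)\le\gamma^2/8$ for large $n$.

The set $\Omega_0$ lies in the convex hull of finitely many points of $\Omega$ at which $\pi\to\pi_\infty>0$. By log-concavity, $\pi$ is eventually bounded below on $\Omega_0$ by a positive constant. Also $\|\pi\|_\infty\le C_k$. So we can fix $\ell\ge24/\gamma^2$ such that $\pi\ge\|\pi\|_\infty/\ell$ on $\Omega_0$ for all large $n$. Now (5) and (C3) give
$$\liminf\ \lambda_\ell(|F|>B)\ge\gamma^2/4\qquad\text{for every fixed integer }B.\tag{8}$$

Apply Step 3 to this $\lambda_\ell$, and let $\lambda_\infty$ be the limit of its $U$-marginals. Since $\lambda_\infty\le\hat\nu_\infty$, it is concentrated on $\Omega$. By (7), its projection onto $\ker\Gamma$ is absolutely continuous. Part 1 of Lemma 7 shows that $\lambda_\infty$ is absolutely continuous. Since $\pi_\infty>0$ on $\Omega$, we conclude that $\lambda_\infty\ll\pi_\infty$.

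On the other hand, $A=\{g>B\}\cup\{g\le-B\}$ is a disjoint union of two $m$-tame sets. By Markov's inequality, $\Pr[U\in A]\le B^{-2}$. Lemma 6 and (8) give
$$\pi_\infty(A)\le B^{-2}+o(1),\qquad\lambda_\infty(A)\ge\gamma^2/4-o(1).$$
So there are sets of arbitrarily small $\pi_\infty$-measure whose $\lambda_\infty$-measure is at least $\gamma^2/5$. This contradicts $\lambda_\infty\ll\pi_\infty$. ∎

## 5. Proof of Theorem 2

Take $n$ from Theorem 8. In this section, constants may depend on $n$ and $K$, and "polynomial" means $(2d/\eta)^{O(1)}$.

Suppose that $y$ is not $\gamma$-uncorrelated. Fix a witness $f$, and let $F=(f-\mathbb Ef)/\operatorname{sd}(f)$. Then $\mathbb E[YF]>\gamma$. We show that Steps 1–5 produce a polynomial-size list $\mathcal L$ which, with probability at least $1/2$, belongs to an $n$-configuration. The objects $F$, $W$ and $\pi$ are used only in the analysis.

### Step 1: normalize and sample

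Use the empirical mean and covariance of a polynomial sample to change coordinates so that $\mu$ is $n$-isotropic. This succeeds with probability at least $0.99$, by affine equivariance, (F1) and Chebyshev's inequality.

Draw $N$ fresh samples. Let $\hat Y_i$ be their labels, standardized by the empirical mean and variance. Define
$$\hat\nu=\frac1N\sum_i\hat Y_i^2\delta_{x_i},\qquad\lambda_\ell^*=\frac1N\sum_i\min(\hat Y_i^2,F(x_i)^2)\,1\{\pi(W^\top x_i)\ge\|\pi\|_\infty/\ell\}\,\delta_{x_i}.$$
The algorithm knows $\hat\nu$. It does not know $\lambda^*_\ell$, which satisfies $\lambda^*_\ell\le\hat\nu$.

We have $|Y|\le2/\eta$. For polynomial $N$, with probability at least $0.99$, all of the following are within any prescribed inverse polynomial of their population versions:

- the standardized labels $\hat Y_i$;
- the masses $\hat\nu(H)$, uniformly over halfspaces $H$;
- the empirical moments of $\mu$ and $\tau$, and the moments of each $\lambda^*_\ell$, up to order $2n$;
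- the masses $\lambda_\ell^*(|F|>B)$ for $\ell,B\le n$.

The second item follows from the VC inequality. The others follow from (F1), Chebyshev's inequality and a union bound. We condition on this event. In particular, (C1) holds.

Let $\Phi_j(x)=(1,x)^{\otimes j}$ and $G_j=\mathbb E\,\Phi_j\Phi_j^\top$. Let $\xi=(2d)^{-C_1}$ for a large constant $C_1$. From the estimated moments, compute matrices $\hat G_j$ with
$$G_j+\xi I\preceq\hat G_j\preceq G_j+3\xi I\qquad(j\le n).$$

The variable $F$ is a function of $U$, and $\mathbb EF^2=1$. So Lemma 5 gives, for every polynomial $q$ of degree at most $j$,
$$\mathbb E\big[q^2F^2;\ \pi(U)\ge\|\pi\|_\infty/\ell\big]\le\ell\beta_j\,\mathbb Eq^2 .$$
Consequently,
$$\int\Phi_j\Phi_j^\top d\lambda_\ell^*\preceq\ell\beta_jG_j+\xi I\preceq\ell\beta_j\hat G_j.\tag{9}$$

### Step 2: remove outliers

We use a polynomial version of soft outlier removal; compare [ABL17]. For each $\ell\le n$, consider the semidefinite program
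$$\text{maximize }\ \lambda(\mathbb R^d)-t/\ell\quad\text{subject to}\quad0\le\lambda\le\hat\nu,\quad t\ge0,\quad\int\Phi_j\Phi_j^\top d\lambda\preceq t\,\ell\beta_j\hat G_j\ \ (j\le n).$$
Compute a feasible pair $(\lambda_\ell,t)$ whose value is within $1/\ell$ of the optimum. Since $(0,0)$ is feasible, $t\le\ell+1\le2\ell$.

By (9), the pair $(\max(\lambda_\ell,\lambda^*_\ell),t+1)$ is also feasible. Hence $(\lambda_\ell^*-\lambda_\ell)_+$ has mass at most $2/\ell$. Allowing $1/n$ for sampling error gives the second part of (C3).

For $q=c\cdot\Phi_j$, feasibility gives
$$\int q^2d\lambda_\ell\le2\ell^2\beta_j\big(\mathbb Eq^2+3\xi|c|^2\big).\tag{10}$$
For $q=(u\cdot x)^j$ with $|u|=1$, we can take $|c|=1$. This gives the first part of (C3).

For $q=\langle P_j,S\rangle$ with $\|S\|=1$, we can take $|c|\le(2d)^{O(1)}$. Choose $C_1$ so that $3\xi|c|^2\le1$. Then (10), Lemma 4 and Cauchy–Schwarz give
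$$\|T_j(\lambda_\ell)\|^2\le2\ell^2\beta_j(b_j^2+1).$$
Lemma 4 and $\mathbb EY^2=1$ likewise give $\|T_j(\tau)\|\le b_j$. All these norms are $O(1)$, independently of $d$ and $\eta$.

### Step 3: capture the tensors $T_j$

We use the following **truncation rule**. Suppose $\|M\|\le b$ and $\|\hat M-M\|_{\rm op}\le\zeta$. Keep the span of the top $\lceil b^2/\zeta^2\rceil$ right singular vectors of $\hat M$, or all of $\mathbb R^d$ if $d$ is smaller. By Weyl's inequality, the remaining singular values of $\hat M$ are at most $2\zeta$. So $|Mr|\le3\zeta$ for every unit vector $r$ orthogonal to this span.

Set $\zeta=1/(3nK^n)$. The entries of $T_j(\lambda)$ are fixed polynomials in moments of $\mu$ and $\lambda$, and these moments are $O(1)$. So we can estimate $T_j(\lambda)$ to within $\zeta$ for all $j\le n$ and $\lambda\in\{\tau,\lambda_1,\dots,\lambda_n\}$.

View each estimate as a $d^{j-1}\times d$ matrix, and apply the truncation rule. The sum $V_0$ of the resulting subspaces has dimension $O(1)$. Every $V\supseteq V_0$ satisfies the first part of (C4).

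### Step 4: capture the cumulants

The norm $\|\kappa_j\|$ can grow with $d$, so Step 3 does not apply to it. We use random Gaussian contractions, a device from tensor decomposition [MSS16].

Fix $3\le j\le n$. For $S\in(\mathbb R^d)^{\otimes(j-2)}$, let $M(S)$ be the symmetric matrix $\kappa_j(S,\cdot,\cdot)$. Define $\hat M(S)$ in the same way, from a symmetric estimate with $\|\hat\kappa_j-\kappa_j\|\le\zeta/2$. By Lemma 4, there is a constant $b$ with
$$\|\kappa_j(v,\cdot)\|\le b,\qquad\|\hat\kappa_j(v,\cdot)\|\le b\qquad\text{for all unit }v.$$

For the standard basis tensors $e_I$, this gives $\|\sum_I\hat M(e_I)^2\|_{\rm op}\le b^2$. Let $G$ be a standard Gaussian tensor. The matrix Gaussian series inequality [Tro15, Thm. 4.1.1] gives
$$\mathbb E\|\hat M(G)\|_{\rm op}\le b\sqrt{2\log(2d)}.$$
Put $s=4b\sqrt{2\log(2d)}/\zeta$. By Markov's inequality, the symmetric set $\mathcal S=\{S:\|\hat M(S)\|_{\rm op}\le s\zeta/2\}$ has Gaussian measure at least $1/2$.

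Let $S_0$ be a tensor product of $j-2$ columns of $W$. Then $\|S_0\|=1$ and $\|M(S_0)\|\le b$. By the symmetry of $\mathcal S$,
$$\Pr[G-sS_0\in\mathcal S]=e^{-s^2/2}\,\mathbb E\big[\cosh(s\langle G,S_0\rangle);\ G\in\mathcal S\big]\ge\tfrac12e^{-s^2/2}=(2d)^{-O(1)}.$$
On this event, $\|\hat M(G)/s-M(S_0)\|_{\rm op}\le\zeta$.

A *trial* draws $K^{j-2}$ independent Gaussian tensors for each $3\le j\le n$. It applies the truncation rule to each matrix $\hat M(G)/s$. It then lets $V$ be the sum of $V_0$ and all the resulting subspaces. In every trial, $\dim V=O(1)$.

With probability at least $(2d)^{-O(1)}$, a trial approximates $M(S_0)$ for all $j$ and all choices of $S_0$ simultaneously. In that case, let $r\perp V$ and $w\in\operatorname{range}W$ be unit vectors. Expanding $j-2$ copies of $w$ in the columns of $W$ gives
$$|\kappa_j(r,w,\dots,w)|\le3\zeta K^{j-2}\le1/n.$$
So (C4) holds for this $V$.

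Run polynomially many trials, so that one succeeds with probability at least $0.99$. For each trial, add to $\mathcal L$ a $(1/n)$-net of the unit sphere of $V$. Each net has $O(1)$ elements.

### Step 5: add heavy directions

We round a convex relaxation, as in robust mean estimation [DL22]. For each $R\le n$, consider the concave function
$$\Psi(X)=\int\min\{x^\top Xx/R^2,1\}\,d\hat\nu\qquad\text{on }\{X\succeq0:\operatorname{tr}X=1\}.$$
Compute $X$ whose value $\Psi$ is within $1/(2n)$ of the maximum. Then $\sup_{|u|=1}h_R(u)\le\Psi+1/(2n)$.

Draw $G\sim\mathcal N(0,X)$, and put $v=G/|G|$. A standard Gaussian has absolute value at least one with probability greater than $0.3$. Therefore $\mathbb E\,h_R(G)\ge0.3\Psi$.

Also $h_R(G)\le(1+|G|^2)h_R(v)$ and $\mathbb E(1+|G|^2)^2\le6$. Cauchy–Schwarz gives $\mathbb E\,h_R(v)^2\ge0.015\Psi^2$. Since $h_R\le1$,
$$\Pr[h_R(v)\ge\Psi/10]\ge\Psi^2/200.$$

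If $\Psi\le1/(2n)$, then (C2) is automatic for this $R$. Otherwise, each draw succeeds with probability at least $1/(800n^2)$. Add $O(1)$ independent draws to $\mathcal L$ for each $R$. Then (C2) holds with probability at least $0.99$.

### Step 6: choose the cut

With probability at least $1/2$, conditions (C1)–(C4) all hold. By Theorem 8, some halfspace with normal in $\mathcal L$ then has advantage at least $1/n$.

Repeat Steps 1–5 independently $O(\log(1/\delta))$ times, and pool the lists in the original coordinates. On a fresh polynomial sample, estimate the advantages of all halfspaces to within $1/(4n)$. By the VC inequality, this can be done with failure probability at most $\delta/2$.

For each listed direction, scan all thresholds by sorting the sample. If some halfspace has estimated advantage at least $3/(4n)$, return it. Otherwise, declare that $y$ is $\gamma$-uncorrelated.

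Except with probability $\delta$, every returned halfspace has advantage at least $\alpha=1/(2n)$, and a halfspace is returned whenever a witness $f$ exists. All steps take polynomial time. This proves Theorem 2, and with it Theorem 1. ∎

## References

- [ABL17] P. Awasthi, M.-F. Balcan, P. Long. The power of localization for efficiently learning linear separators with noise. *J. ACM*, 2017.
- [BK26] K. Balasubramanian, S. Kasiviswanathan. A dimension-free bound on the Poincaré constant of isotropic log-concave measures. arXiv:2610.07728.
- [BKL26] P. Bizeul, B. Klartag, J. Lehec. Presenting a proof of the Kannan–Lovász–Simonovits conjecture. arXiv:2610.05474. The proof builds on a criterion of Song and Zhang.
- [BT67] P. Billingsley, F. Topsøe. Uniformity in weak convergence. *Z. Wahrsch. Verw. Gebiete*, 1967.
- [CKM21] S. Chen, A. Klivans, R. Meka. Learning deep ReLU networks is fixed-parameter tractable. FOCS 2021.
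- [CS10] M. Cule, R. Samworth. Theoretical properties of the log-concave maximum likelihood estimator of a multidimensional density. *Electron. J. Stat.*, 2010.
- [Dan15] A. Daniely. A PTAS for agnostically learning halfspaces. COLT 2015.
- [DGKKS20] I. Diakonikolas, S. Goel, S. Karmalkar, A. Klivans, M. Soltanolkotabi. Approximation schemes for ReLU regression. COLT 2020.
- [DIKM26] I. Diakonikolas, G. Iakovidis, D. Kane, M. Ma. Gaussian partitioning for reliable learning of multi-index models. arXiv:2611.05264.
- [DKKTZ21] I. Diakonikolas, D. Kane, V. Kontonis, C. Tzamos, N. Zarifis. Agnostic proper learning of halfspaces under Gaussian marginals. COLT 2021.
- [DKM26] I. Diakonikolas, D. Kane, M. Ma. Robust learning of multi-index models under logconcave distributions via weak partial learners. FOCS 2026; arXiv:2610.41961.
- [DKR23] I. Diakonikolas, D. Kane, L. Ren. Near-optimal cryptographic hardness of agnostically learning halfspaces and ReLU regression under Gaussian marginals. ICML 2023.
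- [DL22] J. Depersin, G. Lecué. Robust sub-Gaussian estimation of a mean vector in nearly linear time. *Ann. Statist.*, 2022.
- [GKRSW22] P. Gopalan, A. Kalai, O. Reingold, V. Sharan, U. Wieder. Omnipredictors. ITCS 2022.
- [Kla23] B. Klartag. Logarithmic bounds for isoperimetry and slices of convex sets. *Ars Inveniendi Analytica*, 2023.
- [KM99] M. Kearns, Y. Mansour. On the boosting ability of top-down decision tree learning algorithms. *J. Comput. Syst. Sci.*, 1999.
- [LV07] L. Lovász, S. Vempala. The geometry of logconcave functions and sampling algorithms. *Random Structures & Algorithms*, 2007.
- [McC97] R. McCann. A convexity principle for interacting gases. *Adv. Math.*, 1997.
- [MSS16] T. Ma, J. Shi, D. Steurer. Polynomial-time tensor decompositions with sum-of-squares. FOCS 2016.
- [SZB21] M. J. Song, I. Zadik, J. Bruna. On the cryptographic hardness of learning single periodic neurons. NeurIPS 2021.
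- [Tro15] J. Tropp. An introduction to matrix concentration inequalities. *Found. Trends Mach. Learn.*, 2015.
- [vdD98] L. van den Dries. *Tame Topology and O-minimal Structures*. Cambridge University Press, 1998.
- [Wil96] A. Wilkie. Model completeness results for expansions of the ordered field of real numbers by restricted Pfaffian functions and the exponential function. *J. Amer. Math. Soc.*, 1996.
- [WZD26] P. Wang, N. Zarifis, J. Diakonikolas. Efficient optimization on the Euclidean sphere: Riemannian gradient alignment as a unifying principle. arXiv:2609.07723.
- [WZDD25] P. Wang, N. Zarifis, I. Diakonikolas, J. Diakonikolas. Robustly learning monotone single-index models. arXiv:2508.04670.
- [YC04] Y. Yomdin, G. Comte. *Tame Geometry with Application in Smooth Analysis*. Springer, 2004.
- [Zhe26] Z. Zheng. Proper agnostic learning of affine halfspaces under log-concave marginals. arXiv:2611.04344.
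- [ZWDD24] N. Zarifis, P. Wang, I. Diakonikolas, J. Diakonikolas. Robustly learning single-index models via alignment sharpness. ICML 2024.
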